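\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb}

\title{\bf How Difficult Is It to Separate Cliques from Stable Sets\\ in Perfect Graphs?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1991 Yannakakis showed that $O(\log^2 n)$ bits of communication suffice to decide whether a clique and a stable set of an $n$-vertex graph intersect. He deduced that the stable set polytope of a perfect graph is a projection of a polytope with $n^{O(\log n)}$ facets. For general graphs, the exponent $2$ in the first bound is now known to be best possible. We lower it to $3/2+o(1)$ for perfect graphs. As a consequence, every perfect graph has a linear extended formulation of its stable set polytope, and a clique--stable set separator, of size $n^{O(\sqrt{\log n\log\log n})}$.

\vskip 4mm
\noindent {\bf OR/MS subject classification.} Primary: Programming/graphs.
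\end{abstract}

\section{Introduction}

The {\em stable set polytope} ${\rm STAB}(G)$ of a graph $G$ is the convex hull of the incidence vectors of its stable sets. A basic theorem of polyhedral combinatorics, resting on work of Fulkerson, Lov\'asz, and Chv\'atal (see \cite{Ch}), says that $G$ is perfect if and only if ${\rm STAB}(G)$ is defined by $x\ge 0$ and the inequalities $x(C)\le 1$, one for each clique $C$. The slack of this inequality at a stable set $S$ is $1-|C\cap S|$. So the geometry of ${\rm STAB}(G)$ is governed by which cliques meet which stable sets. The graphs in which all maximal cliques meet all maximal stable sets are called {\em CIS} \cite{ABG}. Answering a question of Chv\'atal, Tao, Yang, and Zang \cite{TYZ} recently proved that their recognition is $\mathsf{coNP}$-complete, in spite of the properties they share with perfect graphs. Thus it is hard to tell whether a disjoint maximal pair $C,S$ exists.

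This paper is about how the disjoint pairs are arranged, which is usually measured in three ways. Suppose that Alice is given a clique $C$ and Bob a stable set $S$ of a graph $G$ known to both. Let $D(G)$ be the least number of bits they must exchange, in the worst case, to decide deterministically whether $C\cap S=\emptyset$. A {\em clique--stable set separator} is a family of vertex sets such that, for each disjoint pair $C,S$, some member contains $C$ and avoids $S$; let ${\rm sep}(G)$ be the least size of such a family. Finally, the {\em extension complexity} ${\rm xc}(G)$ is the least number of facets of a polytope that projects onto ${\rm STAB}(G)$. Yannakakis \cite{Ya} proved that $D(G)=O(\log^2 n)$ for every $n$-vertex graph. It follows that ${\rm sep}(G)\le n^{O(\log n)}$ and, if $G$ is perfect, that ${\rm xc}(G)\le n^{O(\log n)}$. His work left the following question.

\vskip 2mm
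\noindent {\bf Problem}. {\em How far can these bounds be lowered for perfect graphs? In particular, is ${\rm xc}(G)$ bounded by a polynomial in $n$?}
\vskip 2mm

Some evidence points toward small bounds. The stable set polytope of a perfect graph has a semidefinite description of polynomial size \cite{GLS}. Polynomial bounds hold for ${\rm xc}(G)$ on comparability graphs \cite{Ya}, and for ${\rm sep}(G)$ on perfect graphs with no balanced skew partition \cite{LT}; see also \cite{HL}. Call two disjoint nonempty vertex sets a {\em pure pair} if all or none of the possible edges between them are present. Bousquet, Lagoutte, and Thomass\'e \cite{BLT} obtained polynomial separators by recursing on pure pairs of linear size, an argument that applies to any hereditary class in which such pairs always exist.

Other evidence points the opposite way. For general graphs, G\"o\"os \cite{Go} showed that ${\rm sep}(G)$ can be superpolynomial. Moreover, $D(G)$ \cite{GPW} and even $\log{\rm sep}(G)$ \cite{BBGJK} can be as large as $(\log n)^{2-o(1)}$, so any substantial improvement must use perfection. The recursion of \cite{BLT} is not available, because Fox \cite{Fo} constructed comparability graphs with no pure pair of linear size. Scott, Seymour, and Spirkl \cite{SSS} proved that perfect graphs have pure pairs of size $n^{1-o(1)}$, but these are too small for that recursion. To our knowledge, the orders of magnitude in the bounds of Yannakakis have remained the best known for the class of all perfect graphs.

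We improve all three bounds. Logarithms are to base $2$.

\vskip 2mm
\noindent {\bf Theorem}. {\em Every perfect graph $G$ with $n\ge 4$ vertices satisfies
\[
D(G)=O\big((\log n)^{3/2}(\log\log n)^{1/2}\big)
\qquad\mbox{and}\qquad
{\rm xc}(G),\ {\rm sep}(G)\le n^{O(\sqrt{\log n\log\log n})}.
\]}

In view of \cite{GPW,BBGJK}, cliques and stable sets are thus strictly easier to separate in perfect graphs than in general graphs. The theorem does not reach a polynomial bound, and that part of the problem is not settled here.

\section{Proof}

A {\em hole} is an induced cycle of length at least four. We use perfection only through the fact that neither a perfect graph nor its complement has an odd hole, until the final deduction about ${\rm xc}(G)$. In particular, everything before that point is symmetric under complementation.

Let $A,B$ be disjoint vertex sets. We say that $A$ is {\em complete} (resp.\ {\em anticomplete}) to $B$ if all (resp.\ no) edges between them are present. An {\em $(x,y)$-pair} is a pure pair $A,B$ with $|A|\ge x$ and $|B|\ge y$. The set $A$ is {\em $\eta$-sparse to} $B$ if each vertex of $A$ has at most $\eta|B|$ neighbors in $B$. A set $L$ is {\em $\eta$-sparse} if each of its vertices has at most $\eta|L|$ neighbors in $L$. The terms {\em $\eta$-dense to} and {\em $\eta$-dense} mean the same in the complement.

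We need three known results. The first is a theorem of R\"odl \cite{Ro}. It is usually stated for edge density, and the form below follows by deleting the vertices of more than twice the average degree. The second is the case of the five-cycle $C_5$ in a theorem of Chudnovsky, Fox, Scott, Seymour, and Spirkl \cite{CFSSS} on almost-bipartite graphs. The third is due to Chudnovsky, Scott, Seymour, and Spirkl \cite{CSSS}.

\vskip 2mm
(1) For every $\varepsilon>0$ there is $\rho\in(0,1]$ such that every $n$-vertex graph with no induced $C_5$ has an $\varepsilon$-sparse or $\varepsilon$-dense set of size at least $\rho n$.

\vskip 2mm
(2) There are $\varepsilon_0\in(0,1]$ and $t>0$ with the following property. If a graph with $n\ge2$ vertices has maximum degree less than $\varepsilon_0n$ and no induced $C_5$, and if $0<\eta\le1$, then it has disjoint sets $A,B$ with $|A|\ge\varepsilon_0\eta^tn$ and $|B|\ge\varepsilon_0n$, and with at most $\eta|A||B|$ edges between them.

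\vskip 2mm
(3) For every tree $F$ there is $\varepsilon_1>0$ such that every graph with $n\ge2$ vertices, maximum degree less than $\varepsilon_1n$, and no induced $F$ has an anticomplete $(\varepsilon_1n,\varepsilon_1n)$-pair.
\vskip 2mm

Let $F$ be the tree obtained from a path $x_1x_2x_3$ by attaching leaves until each $x_i$ has degree three, and let $\varepsilon_1$ be given by (3). Fix
\[
\varepsilon:=10^{-5}\min\{\varepsilon_0,\varepsilon_1\},\qquad \beta:=\varepsilon_0/12,\qquad c:=\varepsilon^3\beta\rho/1000,
\]
where $\rho$ is given by (1) for this $\varepsilon$. From now on, $G$ is a perfect graph.

\vskip 2mm
(4) There is an absolute constant $a$ such that the following hold for $0<\eta\le1/2$.
\begin{itemize}
\item[(i)] Every $(\varepsilon_0/2)$-sparse set $L$ with $|L|\ge2$ contains disjoint sets $A,B$ such that $|A|\ge\eta^a|L|$, $|B|\ge\varepsilon_0|L|$, and $A$ is $\eta$-sparse to $B$.
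\item[(ii)] Every set $P$ with $|P|\ge2$ contains disjoint sets $P',P''$, each of size at least $\eta^a|P|$, such that $P''$ is $\eta$-sparse or $\eta$-dense to $P'$.
\end{itemize}

For (i), apply (2) with $\eta/2$, and keep the vertices of $A$ that have at most $\eta|B|$ neighbors in $B$; at least half of them do. For (ii), apply (1) to $G[P]$, and then (i) to the resulting set, in $G$ or in its complement. If that set is a single vertex, then $|P|\le1/\rho$, and any two vertices of $P$ will serve. Since $\eta\le1/2$, all constant factors can be absorbed into $\eta^a$.

We also record two elementary observations.

\vskip 2mm
(5) If a nonempty set $R$ contains no anticomplete $(|R|/3,|R|/3)$-pair, then $G[R]$ has a component with at least $|R|/3$ vertices.
\vskip 2mm

Otherwise some union of components has between $|R|/3$ and $2|R|/3$ vertices, and it is anticomplete to the rest of $R$.

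\vskip 2mm
(6) Let $v_1,v_2,v_3$ form a triangle, and let $u,u'$ be two nonadjacent vertices outside it, whose neighbors in the triangle are $v_1,v_3$ and $v_2,v_3$, respectively. Then no connected set that is disjoint from these five vertices and anticomplete to the triangle contains neighbors of both $u$ and $u'$.
\vskip 2mm

Indeed, such a set would contain the interior of an induced path from $u$ to $u'$. Closing this path by $u'v_3u$ and by $u'v_2v_1u$ gives two holes whose lengths differ by one.

\vskip 2mm
Here is the idea of the proof. The players maintain a set $W\supseteq C\cap S$ and try to shrink it. As in \cite{BLT}, a pure pair in $W$ lets them discard one of its sides at the cost of one bit. This remains useful when the pair is lopsided: a $(2^{-s}|W|,c|W|)$-pair halves $W$ at an amortized cost of $O(s)$ bits. The other available move is to name a vertex of $C$ or $S$. It costs $\log n$ bits, and in the protocol of \cite{Ya} it only halves $W$. We shall show that, in the absence of lopsided pairs, $O(\log s)$ named vertices can shrink $W$ by a factor of about $2^s$. The reason is statement (9) below. It allows us to cut $W$ into $O(s)$ pieces, each of which is almost complete or almost anticomplete to a constant fraction of the {\em whole} of $W$. These constant fractions overlap, so a few vertices deal with all the pieces at once.

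The next two statements produce the odd holes needed for (9). The device of passing to a minimal set with many neighbors, used in (7), is taken from the literature on pure pairs \cite{CSSS,SSS}.

\vskip 2mm
(7) Let $k\ge1$ and $0<\eta\le1/(1000k)$. Let $P,B$ be disjoint nonempty sets with $|P|\ge2$, and let $y,y_1,\ldots,y_k$ be distinct vertices outside $P\cup B$. Suppose that
\begin{itemize}
\item[(a)] $y$ is complete to $P$ and anticomplete to $B$;
\item[(b)] each $y_j$ is anticomplete to $P$, and each vertex of $B$ is adjacent to some $y_j$;
\item[(c)] $P$ is $\eta$-sparse to $B$, and each vertex of $B\cup\{y_1,\ldots,y_k\}$ has at most $|B|/100$ neighbors in $B$.
\end{itemize}
Then $P\cup B$ contains an anticomplete $(d,|B|/100)$-pair, where $d:=\min\{\eta^a|P|/2,\ |B|/(2k)\}$.
\vskip 2mm

Suppose not. Then, for every $Z\subseteq P\cup B$ with $|Z|\ge d$, fewer than $|B|/100$ vertices of $B\setminus Z$ have no neighbor in $Z$. We call this property $(*)$.

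Take $P',P''\subseteq P$ as in (4)(ii). Let $B'$ consist of the vertices of $B$ that have a neighbor in $P''$ and at most $100\eta|P'|$ neighbors in $P'$. By (c), there are at most $\eta|P'||B|$ edges between $P'$ and $B$. Together with $(*)$, this gives $|B'|\ge0.98|B|$. Partition $B'$ into classes $B_1,\ldots,B_k$ with $y_j$ complete to $B_j$. For each nonempty class, choose $w_j\in B_j$ and a neighbor $q_j\in P''$ of $w_j$.

Delete from $P'$ the neighbors of all the $w_j$. Delete also the neighbors of all the $q_j$ if $P''$ is $\eta$-sparse to $P'$, and their non-neighbors otherwise. At most $101k\eta|P'|\le|P'|/2$ vertices are deleted. The remaining set $Q$ has size at least $d$ and is anticomplete to every $w_j$. Moreover, $Q$ is either complete to every $q_j$ or anticomplete to every $q_j$.

Let $B''$ consist of the vertices of $B'$ that have a neighbor in $Q$ and are adjacent to no $q_j$. Then $B''$ contains no $w_j$, and $|B''|\ge(0.97-k\eta)|B|\ge0.96|B|$ by $(*)$ and (c). Choose a minimal subset $Q_1$ of $Q$ such that the set $K$ of vertices of $B''$ with a neighbor in $Q_1$ has size at least $|B|/4$. By minimality, $|K|\le(1/4+\eta)|B|$, so $|B''\setminus K|\ge|B|/2$. Hence there is an index $j$ for which $U:=(B''\setminus K)\cap B_j$ has size at least $d$.

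By (c), at least $0.23|B|$ vertices of $K$ are adjacent to neither $y_j$ nor $w_j$. By $(*)$, one of them, say $x$, has a neighbor $u\in U$. Let $p\in Q$ be a neighbor of $u$, and let $p'\in Q_1$ be a neighbor of $x$. Since $u\notin K$, the vertices $p'$ and $u$ are nonadjacent. It follows that $y$ and $y_j$ are nonadjacent, for otherwise $yp'xuy_jy$ is a hole of length five.

Consider the path $uw_jq_j$ if $u$ and $w_j$ are adjacent, and the path $uy_jw_jq_j$ if they are not. It is induced, and its interior is anticomplete to $\{y,p,p',x\}$. If $Q$ is complete to $q_j$, close this path by $q_jpu$ and by $q_jp'xu$. Otherwise, close it by $q_jypu$ and by $q_jyp'xu$. Since $u$ and $x$ are adjacent to neither $q_j$ nor $y$, we obtain two holes whose lengths differ by one. One of them is odd, a contradiction. Hence (7) holds.

\vskip 2mm
(8) Let $X$ be a nonempty $2\varepsilon$-sparse set, and let $Y$ be a clique that is disjoint from $X$ and $2\varepsilon$-sparse to $X$. Suppose that the number of vertices of $X$ with a neighbor in $Y$ is between $|X|/3$ and $|X|/2$. Then $X$ contains an anticomplete $(2\varepsilon|X|,2\varepsilon|X|)$-pair.
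\vskip 2mm

Suppose not. Note that $2\varepsilon|X|\ge1$, because some vertex of $Y$ has a neighbor in $X$. Let $R$ be the set of vertices of $X$ with no neighbor in $Y$. By (5), $R$ contains a connected set $R_0$ with $|R_0|\ge|X|/6$. Let $X'$ be the set of vertices of $X\setminus R$ with a neighbor in $R_0$; then $|X'|\ge(1/3-2\varepsilon)|X|\ge|X|/4$. For $x\in X'$, let $T(x)\ne\emptyset$ be its set of neighbors in $Y$. By (6), if $x,x'\in X'$ are nonadjacent, then $T(x)$ and $T(x')$ are disjoint or one contains the other.

Define a graph $H$ on $X'$ by joining distinct $x,x'$ whenever they are adjacent in $G$ or $T(x)\cap T(x')\ne\emptyset$. For each $x$, at most $2\varepsilon|X|$ vertices $x'$ satisfy $T(x)\subseteq T(x')$, since all of them are adjacent to any fixed member of $T(x)$. So $H$ has at most $3\varepsilon|X||X'|$ edges. The set $X''$ of vertices of degree at most $12\varepsilon|X|$ in $H$ therefore has size at least $|X'|/2\ge|X|/8$. Thus $H[X'']$ has maximum degree at most $96\varepsilon|X''|<\varepsilon_1|X''|$. An anticomplete pair of $H$ is also one of $G$, and $\varepsilon_1|X''|\ge2\varepsilon|X|$. By (3), $H$ contains an induced copy of $F$.

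Let $x,x'$ be adjacent in this copy, with $x$ of degree three. We claim that $T(x)\not\subseteq T(x')$. Otherwise, let $z,z'$ be the other two neighbors of $x$ in the copy. The sets $T(z),T(z'),T(x')$ are pairwise disjoint, and hence so are $T(z),T(z'),T(x)$. Therefore $zxz'$ is an induced path of $G$. Together with a vertex of $T(z)$ and a vertex of $T(z')$, it forms a hole of length five. This proves the claim.

By the claim, $T(x_2)$ is incomparable under inclusion with both $T(x_1)$ and $T(x_3)$. It follows that $x_1x_2$ and $x_2x_3$ are edges of $G$. Also, $x_1$ and $x_3$ are nonadjacent in $G$, and $T(x_1)\cap T(x_3)=\emptyset$. Take $v\in T(x_1)\setminus T(x_2)$ and $v'\in T(x_3)\setminus T(x_2)$. Then $vx_1x_2x_3v'v$ is a hole of length five, a contradiction. Hence (8) holds.

\vskip 2mm
We come to the structural heart of the proof.

\vskip 2mm
(9) There is an absolute constant $b\ge1$ with the following property. Let $0<\gamma\le1/2$ and $X\subseteq W\subseteq V(G)$, with $|X|\ge2$. Suppose that $W$ contains no $(\gamma^b|W|,c|W|)$-pair and that $X$ contains no $(c|X|,c|X|)$-pair. Then there are disjoint sets $A\subseteq W$ and $B\subseteq X$ such that $|A|\ge c|W|$, $|B|\ge c|X|$, and $A$ is $\gamma$-sparse or $\gamma$-dense to $B$.
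\vskip 2mm

Any two vertices of $X$ form a pure pair, so $c|X|>1$. Any vertex of $W$ is complete or anticomplete to at least $(|W|-1)/2\ge c|W|$ others, so $\gamma^b|W|>1$.

We shall meet finitely many lower bounds of the form $\alpha\gamma^r|W|$, where $\alpha>0$ and $r\ge0$ are absolute constants that do not depend on $b$; one of them is $c|W|$. A set whose size obeys one of these bounds will be called {\em substantial}. Since $\gamma\le1/2$, we can choose $b$ so large that all these bounds exceed $2\gamma^b|W|$. Then every substantial set has at least two vertices, and no substantial subset of $W$ is anticomplete to a subset of $W$ of size at least $c|W|$.

Choose $X_0\subseteq X$ of size $\lfloor|X|/2\rfloor\ge|X|/3$. By (1), and by passing to the complement if necessary, we may assume that $W\setminus X_0$ contains an $\varepsilon$-sparse set $L_0$ with $|L_0|\ge\rho|W|/2$. Our first step is to make this set much sparser.

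\vskip 2mm
(10) $L_0$ contains an $\varepsilon^3\gamma$-sparse set $L_1$ with $|L_1|\ge\beta|L_0|$.
\vskip 2mm

Suppose not, and put $\lambda:=\beta\varepsilon^3\gamma$. Then every subset of $L_0$ of size at least $\beta|L_0|$ contains a vertex with more than $\lambda|L_0|$ neighbors in that subset. Given $M\subseteq L_0$, repeatedly remove such a vertex (a {\em center}) together with its remaining neighbors, until fewer than $\beta|L_0|$ vertices of $M$ are left. Let $M^*$ be the set of removed vertices that are not centers. There are at most $1/\lambda$ centers, every vertex of $M^*$ is adjacent to one of them, and $|M^*|\ge(|M|-\beta|L_0|)/2$.

First take $M=L_0$. Then $|L_0^*|\ge|L_0|/3$, so $L_0^*$ is $3\varepsilon$-sparse. Apply (4)(i) to $L_0^*$ with $\eta:=\lambda/8000$. We obtain disjoint sets $A_0,B_0\subseteq L_0^*$ such that $A_0$ is $\eta$-sparse to $B_0$, $|A_0|\ge\eta^a|L_0|/3$, and $|B_0|\ge4\beta|L_0|$. Some center $y$ is complete to a set $P_0\subseteq A_0$ with $|P_0|\ge\lambda|A_0|$.

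Next let $M$ consist of the vertices of $B_0$ that are nonadjacent to $y$ and have at most $4\eta|P_0|$ neighbors in $P_0$. Then $|M|\ge3|B_0|/4-\varepsilon|L_0|\ge|B_0|/2$. Let $y_1,\ldots,y_k$ be the centers obtained from this $M$, and put $B:=M^*$. Thus $k\le1/\lambda$ and $|B|\ge|B_0|/8\ge\beta|L_0|/2$. Let $P$ be the set of vertices of $P_0$ adjacent to no $y_j$. As $4\eta k\le1/2$, we have $|P|\ge|P_0|/2$, so $P$ is substantial.

The set $P$ is $8\eta$-sparse to $B$, with $8\eta\le1/(1000k)$, and $\varepsilon|L_0|\le|B|/100$. So (7) applies with $8\eta$ in place of $\eta$. It yields a substantial set anticomplete to a set of size at least $|B|/100\ge c|W|$, both inside $W$. This contradiction establishes (10).

Note that $c|W|\le\varepsilon^3|L_1|/500$.

\vskip 2mm
(11) There are $L\subseteq L_1$ and $X_1\subseteq X_0$ such that $|L|\ge\varepsilon^2|L_1|$, $|X_1|\ge|X_0|/10$, and $X_1$ is $\varepsilon$-sparse or $\varepsilon$-dense to $L$.
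\vskip 2mm

Suppose not. Say that a vertex {\em splits} $L$ if it has more than $\varepsilon|L|$ neighbors and more than $\varepsilon|L|$ non-neighbors in $L$. Then every $L\subseteq L_1$ with $|L|\ge\varepsilon^2|L_1|$ is split by all but fewer than $|X_0|/5$ vertices of $X_0$. So we can choose $v_1,v_2,v_3\in X_0$ such that $v_1$ splits $L_1$, $v_2$ splits both parts determined by $v_1$, and $v_3$ splits all four parts determined by $v_1$ and $v_2$. These three vertices are distinct, and each of the eight possible adjacency patterns to them is shared by more than $\varepsilon^3|L_1|$ vertices of $L_1$.

Suppose that $v_i$ and $v_j$ are nonadjacent for some $i\ne j$. By the hypothesis on $W$, there is an edge $uu'$ in $L_1$ with $u$ adjacent to $v_i$ but not to $v_j$, and $u'$ adjacent to $v_j$ but not to $v_i$. By (10), some common neighbor $w\in L_1$ of $v_i$ and $v_j$ is adjacent to neither $u$ nor $u'$. Then $v_iuu'v_jwv_i$ is a hole of length five.

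Hence $v_1,v_2,v_3$ form a triangle. By (5), $L_1$ contains a connected set $R_0$ that is anticomplete to this triangle and has size at least $\varepsilon^3|L_1|/3$. Fewer than $c|W|$ vertices of $L_1\setminus R_0$ have no neighbor in $R_0$. Since each vertex of $L_1$ has at most $\varepsilon^3|L_1|/2$ neighbors in $L_1$, we can choose nonadjacent vertices $u,u'\in L_1$ with the patterns required in (6), both having neighbors in $R_0$. This contradicts (6) and establishes (11).

\vskip 2mm
Fix $L$ and $X_1$ as in (11). Then $L$ is $\varepsilon\gamma$-sparse and $|L|\ge300c|W|$. By (1), $X_1$ contains an $\varepsilon$-sparse or $\varepsilon$-dense set $X_2$ with $|X_2|\ge\rho|X|/30$. In particular, $\varepsilon|X_2|\ge c|X|>1$. Assume that the conclusion of (9) fails. Then

\vskip 2mm
(12) for every $B\subseteq X_2$ with $|B|\ge|X_2|/4$, fewer than $|L|/8$ vertices of $L$ have at most $\gamma|B|$ neighbors in $B$, and fewer than $|L|/8$ have at most $\gamma|B|$ non-neighbors in $B$.
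\vskip 2mm

We derive a contradiction in each of three cases.

\vskip 2mm
Case 1. $X_2$ is $\varepsilon$-sparse to $L$.
\vskip 2mm

Let $L'\subseteq L$ with $|L'|\ge|L|/4$. By (12), there are more than $\gamma|X_2||L|/8$ edges between $L'$ and $X_2$. So some vertex of $X_2$ has more than $\gamma|L|/8$ neighbors in $L'$. Choose $y_1,\ldots,y_k\in X_2$ successively, each adjacent to more than $\gamma|L|/8$ vertices of $L$ that are adjacent to none of its predecessors. Stop as soon as the set $K$ of their neighbors in $L$ has size at least $|L|/2$. Then $k\le8/\gamma$ and $|K|\le(1/2+\varepsilon)|L|$.

Choose one more vertex $y\in X_2$ whose set $P$ of neighbors in $L\setminus K$ has size more than $\gamma|L|/8$. Let $B$ be the set of non-neighbors of $y$ in $K$. Then $P$ is substantial and $|B|\ge|L|/3$. Since $L$ is $\varepsilon\gamma$-sparse, $P$ is $(\gamma/8000)$-sparse to $B$. So (7) applies with $\eta=\gamma/8000$. It yields a substantial set anticomplete to a set of size at least $|L|/300\ge c|W|$, both inside $W$, which is impossible.

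\vskip 2mm
Case 2. $X_2$ is $\varepsilon$-dense to $L$, and $X_2$ is $\varepsilon$-sparse.
\vskip 2mm

Let $L'\subseteq L$ with $|L'|\ge|L|/4$. Then fewer than $|X_2|/4$ vertices of $X_2$ have at most $\gamma|L'|/2$ non-neighbors in $L'$. Otherwise, let $B$ be the set of these vertices; at least half of the vertices of $L'$ would have at most $\gamma|B|$ non-neighbors in $B$, contrary to (12).

In particular, some vertex of $X_2$ has a non-neighbor in each such $L'$. By adding vertices one at a time, we can therefore find $Y\subseteq X_2$ such that the set $K$ of vertices of $L$ with a non-neighbor in $Y$ satisfies $|L|/2\le|K|\le(1/2+\varepsilon)|L|$. For each $u\in K$, fix a non-neighbor $f(u)\in Y$. Say that $v\in X_2$ {\em blocks} $u$ if $v$ is equal or adjacent to $f(u)$. Each $u\in K$ is blocked by at most $2\varepsilon|X_2|$ vertices, so at most $|X_2|/2$ vertices block more than $4\varepsilon|K|$ members of $K$.

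Hence some $v\in X_2$ blocks at most $4\varepsilon|K|$ members of $K$ and has more than $\gamma|L|/8$ non-neighbors in $L\setminus K$. These non-neighbors form a substantial set. On the other side, at least $(1-4\varepsilon)|K|-\varepsilon|L|\ge|L|/3$ vertices of $K$ are adjacent to $v$ and not blocked by $v$. So there is an edge $uu'$, where $u\in L\setminus K$ is nonadjacent to $v$, and $u'\in K$ is adjacent to $v$ and not blocked by $v$.

Put $y:=f(u')$. Then $y$ is adjacent to $u$, since $u\notin K$, but to neither $u'$ nor $v$. All but at most $4\varepsilon|L|$ vertices of $L$ are adjacent to both $y$ and $v$ and to neither $u$ nor $u'$. If $w$ is one of them, then $yuu'vwy$ is a hole of length five, which is impossible.

\vskip 2mm
Case 3. $X_2$ is $\varepsilon$-dense to $L$, and $X_2$ is $\varepsilon$-dense.
\vskip 2mm

Let $L'$ be the set of vertices of $L$ with at most $2\varepsilon|X_2|$ non-neighbors in $X_2$; then $|L'|\ge|L|/2$. We grow a stable set $Y\subseteq L'$, starting from the empty set. Let $B$ denote the set of vertices of $X_2$ that are complete to the current $Y$. As long as $|B|>2|X_2|/3$, add to $Y$ a vertex of $L'$ that has no neighbor in $Y$ and has more than $\gamma|B|$ non-neighbors in $B$.

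Such a vertex always exists. Indeed, each earlier step removed more than $\gamma|X_2|/2$ vertices from $B$, so $|Y|\le1/\gamma$. Thus at most $\varepsilon|L|$ vertices of $L$ have a neighbor in $Y$, and by (12) fewer than $|L|/8$ vertices fail the second requirement.

When the process stops, the number of vertices of $X_2$ with a non-neighbor in $Y$ is between $|X_2|/3$ and $(1/3+2\varepsilon)|X_2|$. Now apply (8) to $X_2$ and $Y$ in the complement of $G$. It gives a pure pair in $X_2$ with both sides of size at least $2\varepsilon|X_2|\ge c|X|$, contrary to the hypothesis on $X$. The proof of (9) is complete.

\vskip 2mm
We can now construct the protocol. We view a protocol as a rooted tree. At each inner node, one of the players selects a child according to his or her own input, and each leaf carries the answer. Our aim is to bound the number of leaves. Put
\[
s:=\big\lceil\sqrt{\log n\log\log n}\,\big\rceil\ge2,\qquad \gamma:=2^{-s},\qquad m:=\lceil s/c\rceil,\qquad \ell:=\lceil(2/c)\ln m\rceil+1.
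\]

{\bf The protocol.} The players keep a set $W\supseteq C\cap S$ known to both, initially $V(G)$. All choices of pairs and sets below follow a rule fixed in advance, so they need no communication. If $W=\emptyset$, the answer is known. If $|W|=1$, each player says whether the vertex of $W$ lies in his or her set. Otherwise they play one round, which replaces $W$ by a smaller set, and repeat.

Given a pure pair, the players can {\em drop a side} using one bit. If the pair is anticomplete, then $C$ avoids one of its sides, and Alice indicates such a side. If it is complete, Bob does the same for $S$. In both cases the indicated side is disjoint from $C\cap S$.

If $W$ contains a $(\gamma^b|W|,c|W|)$-pair, the round consists of dropping a side of this pair from $W$. Suppose that $W$ contains no such pair. As noted in the proof of (9), we then have $\gamma|W|\ge\gamma^b|W|>1$. The round has three stages.

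\vskip 2mm
{\em Stage 1.} Put $X:=W$, and repeat the following step while $|X|>\gamma|W|$. If $X$ contains a $(c|X|,c|X|)$-pair, drop a side of it from $X$. If not, apply (9) to $W$ and $X$, record the resulting sets as a new pair $A_i,B_i$, and remove $B_i$ from $X$.

Each step multiplies $|X|$ by at most $1-c$, so there are at most $m$ steps. At the end, $|X|\le\gamma|W|$, the sets $B_i$ are pairwise disjoint, and $C\cap S\subseteq X\cup\bigcup_iB_i$. Let $I_1$ be the set of indices $i$ for which $A_i$ is $\gamma$-sparse to $B_i$, and let $I_2$ be the set of the remaining indices.

\vskip 2mm
{\em Stage 2.} For a nonempty set $J$ of indices, let $Z(J)$ be the set of vertices of $W$ that lie in $A_i$ for at least $c|J|/2$ indices $i\in J$. Since
\[
c|W||J|\le\sum_{i\in J}|A_i|\le|Z(J)||J|+c|W||J|/2,
\]
we have $|Z(J)|\ge c|W|/2$. If $C$ avoids $Z(J)$ for some nonempty $J\subseteq I_1$, then Alice sends such a $J$, and the round ends with $W$ replaced by $W\setminus Z(J)$. Otherwise she passes, and Bob does the same with $S$ and $I_2$. If he passes too, they go on to Stage 3.

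\vskip 2mm
{\em Stage 3.} Alice builds a set $C'\subseteq C$ that meets $A_i$ for every $i\in I_1$. While the set $J$ of indices $i\in I_1$ with $C'\cap A_i=\emptyset$ is nonempty, she adds to $C'$ a vertex of $C\cap Z(J)$, which exists because she passed. Each addition multiplies $|J|$ by at most $1-c/2$, so $|C'|\le\ell$. In the same way, Bob builds a set $S'\subseteq S$ of size at most $\ell$ that meets $A_i$ for every $i\in I_2$. They exchange $C'$ and $S'$.

For $i\in I_1$, take a vertex of $C'\cap A_i$, and let $B_i'$ be its set of neighbors in $B_i$; then $C\cap B_i\subseteq B_i'$. For $i\in I_2$, take a vertex of $S'\cap A_i$, and let $B_i'$ be its set of non-neighbors in $B_i$; then $S\cap B_i\subseteq B_i'$. In both cases $|B_i'|\le\gamma|B_i|$. The round ends with $W$ replaced by $X\cup\bigcup_iB_i'$. This set contains $C\cap S$ and has size at most $2\gamma|W|$.

\vskip 2mm
Since $m=O(s)$ and $\ell\log(n+1)=O(\log n\log\log n)=O(s^2)$, there is a number $\kappa=O(s)$, with $\kappa\ge1$, such that
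\[
(1-c)^\kappa\le\gamma^b,\qquad 2^{2m+1}(1-c/2)^\kappa\le\tfrac12,\qquad 2^m(n+1)^{2\ell}(2\gamma)^\kappa\le\tfrac12 .
\]

(13) For every real $x\ge1$, the protocol started from a set $W$ with $|W|\le x$ has at most $4x^\kappa$ leaves.
\vskip 2mm

We use induction on $w:=|W|$. The statement is clear for $w\le1$, so let $w\ge2$. If the round drops a side of a $(\gamma^bw,cw)$-pair, then both possible successors of $W$ are nonempty, and the number of leaves is at most
\[
4w^\kappa\big((1-\gamma^b)^\kappa+(1-c)^\kappa\big)\le4w^\kappa .
\]
Otherwise, Stage 1 has at most $2^m$ outcomes. After each of them, the round can end in at most $2^{m+1}$ ways in Stage 2, and in at most $(n+1)^{2\ell}$ ways in Stage 3. As $(1-c/2)w\ge1$ and $2\gamma w\ge1$, the number of leaves is at most
\[
4w^\kappa\cdot2^m\big(2^{m+1}(1-c/2)^\kappa+(n+1)^{2\ell}(2\gamma)^\kappa\big)\le4w^\kappa .
\]
Hence (13) holds.

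\vskip 2mm
By (13), the whole protocol has at most $4n^\kappa=n^{O(\sqrt{\log n\log\log n})}$ leaves. The three bounds now follow by standard arguments \cite{KN,Ya}.

\vskip 2mm
{\bf Communication.} The protocol tree can be made binary without changing the number of leaves. A binary protocol with $N$ leaves can be rebalanced to have depth $O(\log N)$ \cite[Chapter 2]{KN}. Hence $D(G)=O(\kappa\log n)=O((\log n)^{3/2}(\log\log n)^{1/2})$.

\vskip 2mm
{\bf Separation.} The inputs that reach a leaf $r$ form a product ${\cal C}_r\times{\cal S}_r$ of a family of cliques and a family of stable sets. Let ${\cal R}$ be the set of leaves that are reached by some input and carry the answer ``disjoint''. The products indexed by ${\cal R}$ partition the set of disjoint pairs $C,S$. For $r\in{\cal R}$, the union of the cliques in ${\cal C}_r$ avoids every member of ${\cal S}_r$. These unions form a separator, so ${\rm sep}(G)\le4n^\kappa$.

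\vskip 2mm
{\bf Extension complexity.} Consider the polytope defined by $x\in\mathbb R^{V(G)}_{\ge0}$, $z\in\mathbb R^{\cal R}_{\ge0}$, and the equations
\[
x(C)+\sum_{r\in{\cal R}:\ C\in{\cal C}_r}z_r=1\qquad\mbox{for every clique $C$ of $G$.}
\]
It has at most $n+|{\cal R}|$ facets. Each of its points satisfies all the clique inequalities, so its projection onto $x$ lies in ${\rm STAB}(G)$, as $G$ is perfect. Conversely, given a stable set $S$, let $x$ be its incidence vector, and put $z_r=1$ if $S\in{\cal S}_r$ and $z_r=0$ otherwise. For each clique $C$, the sum in the equation is then $1$ if $C\cap S=\emptyset$ and $0$ if not, so the equation holds. Thus the projection is exactly ${\rm STAB}(G)$, and ${\rm xc}(G)\le n+4n^\kappa$. The theorem follows. \hfill$\Box$

\end{document}
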